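\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\lu}{\underline{u}}

\title[An exact survival test for branching Brownian motion]{An exact test for the survival of\\ branching Brownian motion above a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how closely one line of descent in branching Brownian motion (BBM) can follow the curve $2t$.
For every continuous nondecreasing $\phi(t)=O(t^{1/3})$, we show that some lineage eventually stays above $2t-\phi(t)$ if and only if an explicit first-order ODE has a global solution.
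The test holds in every dimension, in all directions at once, and for branching random walks.
It settles the critical case left open by Jaffuel, shows that the correction $t^{1/3}/\log^2t$ found by Roberts is sharp, and yields all further iterated-logarithm corrections.
\end{abstract}

\maketitle

\section{Introduction}

Branching Brownian motion (BBM) describes a population whose members diffuse and split independently.
The population spreads at a constant speed, and its leading edge is understood in great detail.
Bramson~\cite{Bramson} found the typical position of the edge, while the integral tests of Hu~\cite{Hu} and of Graham, Mytnik, and Ryzhik~\cite{GMR} describe its rare advances.
However, no single family keeps pace with the edge: every line of descent falls far behind from time to time.
In this paper we determine how small this lag can be.

Start one particle at the origin of $\R^d$, $d\ge1$.
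Each particle moves as a Brownian motion with generator $\Delta$ and splits in two at rate $1$.
Let $\cP_t$ be the population at time $t$ and $X_t(p)$ the position of $p\in\cP_t$.
Almost surely, $t^{-1}\max_p|X_t(p)|\to2$.
A \emph{ray} is an infinite line of descent, and we write $X_t$ for its position.
A \emph{lag} is a continuous nondecreasing function $\phi\colon[0,\infty)\to[0,\infty)$ with $\phi(t)=O(t^{1/3})$ as $t\to\infty$.
When $d=1$, we ask whether some ray satisfies
\begin{equation}\label{eq:question}
X_t\ge 2t-\phi(t)\quad\text{for all large }t.
\end{equation}
If $\phi(0)>0$, the Markov property shows that this has positive probability exactly when BBM killed on the curve $2t-\phi(t)$ can survive.

The question goes back to Kesten~\cite{Kesten}.
He showed that when $\phi$ is a positive constant, the killed process is alive at time $t$ with probability
\begin{equation}\label{eq:Kesten}
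\exp\big(-(3\pi^2t)^{1/3}+O(\log^2t)\big).
\end{equation}
The scale $t^{1/3}$ also governs the best lag over a finite horizon~\cite{FZ,FHS}.
For the infinite horizon, Jaffuel~\cite{Jaffuel} studied branching random walks with $\phi(t)=at^{1/3}$.
He proved extinction for $a<A$ and survival for $a>A$, where
\begin{equation}\label{eq:A}
A:=\tfrac32(6\pi^2D)^{1/3}
\end{equation}
and $D$ is a diffusivity, equal to $1$ for BBM.
He left the case $a=A$ open.
Roberts~\cite{Roberts} then showed that BBM survives when $a=A$, and even with the smaller lag $At^{1/3}(1-\log^{-2}t)$, but he did not prove a matching extinction result.
To our knowledge, it has remained unknown whether his curve can be improved, and for branching random walks the case $a=A$ has remained open.
Recent work on the paths that carry the derivative martingale~\cite{BCF} and on killing along a line~\cite{RSY} concerns other regimes.

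We give a necessary and sufficient condition.
Call a continuous function $\phi$ \emph{viable} if the equation
\begin{equation}\label{eq:ODE}
\dot\psi=-\frac{D\pi^2}{(\phi+\psi)^2}
\end{equation}
has a solution with $\phi+\psi>0$ on some half-line $[T,\infty)$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $D=1$, and let $\phi$ be a lag.
\begin{enumerate}
\item[(i)] If $\phi$ is viable, then almost surely, for every $\theta\in S^{d-1}$, some ray satisfies $\theta\cdot X_t\ge2t-\phi(t)$ for all large $t$.
\item[(ii)] If $\phi$ is not viable, then almost surely no ray satisfies $|X_t|\ge2t-\phi(t)$ for all large $t$.
\end{enumerate}
\end{theorem}

\noindent
Thus the dimension plays no role and there are no exceptional directions, in contrast with the behavior of the leading edge in~\cite{GMR}.
We do not treat barriers for which $\phi$ is not monotone or $t^{-1/3}\phi$ is unbounded, except by comparison with lags.

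The same test holds in discrete time.
Consider a branching random walk on $\R$ in which each particle has $N$ children, with displacements $Y_1,\dots,Y_N$.
We use the standard normalization that makes the speed zero,
\begin{equation}\label{eq:boundary}
\E\sum_ie^{Y_i}=1,\qquad \E\sum_iY_ie^{Y_i}=0,\qquad 2D:=\E\sum_iY_i^2e^{Y_i}>0,
\end{equation}
and we assume that for some $\delta\in(0,1]$,
\begin{equation}\label{eq:moments}
\E N^{1+\delta}+\E\sum_ie^{(1+\delta)Y_i}<\infty.
\end{equation}

\begin{theorem}\label{thm:BRW}
Assume \eqref{eq:boundary} and \eqref{eq:moments}, and let $\phi$ be a lag.
Start the walk at $0$,  and kill each particle of generation $n$ that lies below $-\phi(n)$.
The resulting process survives with positive probability if and only if $\phi$ is viable.
\end{theorem}

The test is easy to apply.
Write $\log_1=\log$ and $\log_{j+1}=\log\circ\log_j$.

\begin{corollary}\label{cor:logs}
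Let $k\ge1$ and $\beta\in\R$, and let $\phi$ be a lag such that for large $t$,
\begin{equation}\label{eq:hierarchy}
\phi(t)=At^{1/3}\Big[1-\sum_{j=1}^{k-1}\frac1{(\log_1t\cdots\log_jt)^2}-\frac{\beta}{(\log_1t\cdots\log_kt)^2}\Big].
\end{equation}
Then $\phi$ is viable if and only if $\beta\le1$.
\end{corollary}

\noindent
The case $k=1$, $\beta=0$ shows that branching random walks survive at Jaffuel's critical barrier.
The case $k=1$, $\beta=1$ is Roberts's curve.
His constant cannot be increased, but his curve can be improved by a term of order $t^{1/3}(\log t\,\log\log t)^{-2}$.

Just beyond the threshold, the population dies out at a stretched exponential rate whose exponent depends continuously on $\beta$.

\begin{theorem}\label{thm:rate}
Let $d=D=1$, and let $\phi$ be as in \eqref{eq:hierarchy} with $k=1$, $\beta>1$, and $\phi(0)>0$.
As $S\to\infty$, BBM killed on the curve $2t-\phi(t)$ is alive at time $S$ with probability
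\[
\exp\big(-S^{\gamma+o(1)}\big),\qquad \gamma:=\frac13\exp\Big(-\frac{2\pi}{\sqrt{\beta-1}}\Big).
\]
\end{theorem}

Viability can also be expressed as an integral inequality of Hardy type.

\begin{proposition}\label{prop:Hardy}
A lag $\phi$ is viable if and only if
\[
\sup_m\int_0^\infty\Big[\tfrac32(2\pi^2D)^{1/3}\,m^{1/3}|\dot m|^{2/3}-\phi\,|\dot m|\Big]dt<\infty,
\]
where $m$ ranges over absolutely continuous nonincreasing functions with compact support and $m(0)=1$.
\end{proposition}

Our method resembles that of~\cite{GMR}.
The guiding idea there is that one particle which reaches a distant threshold changes the future of the process for good.
The chance of such an excursion is encoded by an ancient solution of the Fisher--KPP equation in a moving domain.
A Kolmogorov-type test is then read off from exponentially tilted sub- and supersolutions, and McKean's formula turns these bounds into almost sure statements.
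We apply these last two tools to survival.
The new feature is that the threshold is not given in advance: it is the unknown $\psi$ in \eqref{eq:ODE}.
Nearby solutions of \eqref{eq:ODE} separate at a polynomial rate, and this absorbs every error that we make.
For this reason an approximate calculation yields an exact test.

Several ingredients are older.
Equation \eqref{eq:ODE} with $\phi=at^{1/3}$ appears in~\cite{Jaffuel}, where it arises from moment computations.
For linear barriers, the survival probability was studied through its nonlinear equation by Derrida and Simon~\cite{DS}, and with sub- and supersolutions by B\'erard and Gou\'er\'e~\cite{BG}.
The quadratic exponent in our test functions is an analytic form of the change of measure used for moving strips in~\cite{Novikov,HR}.

\subsection*{Organization}
Section~\ref{sec:outline} explains the approach and reduces Theorem~\ref{thm:main} to three statements.
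Section~\ref{sec:ODE} analyzes \eqref{eq:ODE} and proves Corollary~\ref{cor:logs} and Proposition~\ref{prop:Hardy}.
We build our test functions in Section~\ref{sec:strips}.
We use them to prove survival in Section~\ref{sec:survival}, and extinction together with Theorem~\ref{thm:rate} in Section~\ref{sec:extinction}.
Section~\ref{sec:BRW} treats branching random walks.

\section{Proof outline}\label{sec:outline}

\subsection{Excursions and ancient solutions}

We begin with a heuristic, which is not used in the proofs.
Let $d=1$ and work in the frame $y=x-2t$.
Let $v(t,y)$ be the probability that a particle at $(t,y)$ founds a ray that stays above $-\phi$.
In the region $y>-\phi(t)$, it solves
\begin{equation}\label{eq:KPP}
\partial_tv+\partial_y^2v-2\partial_yv+v-v^2=0.
\end{equation}
After time reversal, $v$ is an ancient solution of the Fisher--KPP equation, and we wish to know whether it vanishes.
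The tilt $v=e^yw$ turns \eqref{eq:KPP} into
\begin{equation}\label{eq:tilted}
\partial_tw+\partial_y^2w=e^yw^2.
\end{equation}

Suppose $v\not\equiv0$, and let $\psi(t)$ be the level at which $v$ becomes of order one.
A single excursion to this level gives the population a good chance of surviving forever.
Below it, the right side of \eqref{eq:tilted} is negligible.
So $w$ should resemble the principal Dirichlet eigenfunction of the interval $(-\phi,\psi)$, with amplitude $e^{-\psi}$ up to polynomial factors.
The eigenvalue is $\pi^2/(\phi+\psi)^2$, and this gives \eqref{eq:ODE}.

The heuristic ignores polynomial factors and the roughness of $\phi$.
Our first lemma says that much larger errors are harmless.

\begin{lemma}\label{lem:stable}
Let $\phi$ be a lag.
There exists $\eta\in(0,\frac1{10}]$ such that the following hold for every $M\ge1$.
\begin{enumerate}
\item[(i)] If $\phi$ is viable, then so is $\phi\big((t^{1/3}-1)^3\big)-Mt^\eta$.
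\item[(ii)] If $\phi$ is not viable, then neither is $\phi\big((t^{1/3}+1)^3\big)+Mt^\eta$.
\end{enumerate}
\end{lemma}

We use this room to construct a subsolution and a supersolution of \eqref{eq:KPP}.
They lead to the next two propositions, which concern BBM with $D=1$.

\begin{proposition}\label{prop:survival}
Let $\phi$ be a viable lag.
With positive probability, for every $\theta\in S^{d-1}$, some ray satisfies $\theta\cdot X_t\ge2t-\phi(t)+t^\eta-1$ for all large $t$.
\end{proposition}

\begin{proposition}\label{prop:extinction}
Let $d=1$, and let $\phi$ be a lag that is not viable.
There exists $C>0$ such that for each large integer $T$ there is a finite $S>T$ with
\[
\P\big[\text{some lineage satisfies }X_t\ge2t-\phi(t)\text{ for all }t\in[T,S]\big]\le Ce^{-T^{1/3}}.
\]
\end{proposition}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $\phi$ is viable, and let $p_0>0$ be the probability in Proposition~\ref{prop:survival}.
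The particles alive at time $n$ found independent translated copies of the BBM.
Because $\phi$ is nondecreasing and $t^\eta\to\infty$, the conclusion of (i) holds as soon as one copy has the property in the proposition.
Hence (i) fails with probability at most $\E(1-p_0)^{|\cP_n|}$, which tends to $0$.

Suppose $\phi$ is not viable.
If $d=1$, a ray satisfying \eqref{eq:question} realizes the event in Proposition~\ref{prop:extinction} for all large $T$.
By Fatou's lemma there is almost surely no such ray.
The same holds for $-X$, which proves (ii).

If $d\ge2$, It\^o's formula along each lineage gives
\[
|X_t|=B_t+\int_0^t\frac{d-1}{|X_s|}\,ds,\qquad B_t:=\int_0^t\frac{X_s}{|X_s|}\cdot dX_s.
\]
By L\'evy's characterization, $B$ is a one-dimensional BBM with the same genealogy.
A ray with $|X_t|\ge2t-\phi(t)$ for large $t$ therefore has $B_t\ge2t-\phi(t)-d\log(1+t)$ for large $t$.
Viability is preserved when $\phi$ increases (see Section~\ref{sec:ODE}), so Lemma~\ref{lem:stable}(ii) shows that the lag $\phi+d\log(1+t)$ is not viable.
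The one-dimensional case now applies.
\end{proof}

\section{The threshold equation}\label{sec:ODE}

A \emph{subsolution} of \eqref{eq:ODE} is a $C^1$ function $\psi$ with $\phi+\psi>0$ and $\dot\psi\le-D\pi^2/(\phi+\psi)^2$.
A solution that starts above a subsolution remains above it.
Hence $\phi$ is viable as soon as there is a subsolution on a half-line.
A subsolution for $\phi$ is also one for any larger function, so viability is preserved when $\phi$ increases.

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Choose $K>0$ with $\phi(t)\le Kt^{1/3}/2$ for large $t$, and let
\[
\eta:=\min\Big\{\frac1{10},\frac{D\pi^2}{16K^3}\Big\},\qquad \tau:=(t^{1/3}-1)^3.
\]
We prove (i) for any viable continuous function $f$ with $f(t)\le Kt^{1/3}$ for large $t$.
Let $\psi$ be a corresponding solution, and set
\[
\tilde f(t):=f(\tau)-Mt^\eta,\qquad \tilde\psi(t):=\psi(\tau)+2Mt^\eta.
\]
Write $L:=f(\tau)+\psi(\tau)$ and $\tilde L:=\tilde f+\tilde\psi=L+Mt^\eta$.
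Since $\psi$ decreases, $\tilde L\le2Kt^{1/3}$ for large $t$.
Thus $r:=Mt^\eta/\tilde L\in(0,1)$ is much larger than $t^{-1/3}$.
We have $(\tilde L/L)^2\ge1+2r$ and $\dot\tau\ge1-2t^{-1/3}$, so for large $t$,
\[
\frac{\dot\tau}{L^2}-\frac1{\tilde L^2}\ge\frac{2r-6t^{-1/3}}{\tilde L^2}\ge\frac{Mt^\eta}{\tilde L^3}\ge\frac{Mt^{\eta-1}}{8K^3}.
\]
It follows that
\[
\frac{d\tilde\psi}{dt}+\frac{D\pi^2}{\tilde L^2}\le Mt^{\eta-1}\Big(2\eta-\frac{D\pi^2}{8K^3}\Big)\le0.
\]
So $\tilde\psi$ is a subsolution and $\tilde f$ is viable.
This proves (i).

For (ii), take $f(t)=\phi((t^{1/3}+1)^3)+Mt^\eta$.
Then $\tilde f\le\phi$, so if $f$ were viable, $\phi$ would be too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Hardy}]
Let $\psi$ solve \eqref{eq:ODE}, write $L=\phi+\psi$, and let $m$ be as in the statement.
The arithmetic--geometric mean inequality gives
\[
\frac{d}{dt}(m\psi)=\phi|\dot m|-\Big(|\dot m|L+\frac{D\pi^2m}{L^2}\Big)\le\phi|\dot m|-\tfrac32(2\pi^2D)^{1/3}m^{1/3}|\dot m|^{2/3},
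\]
with equality when $|\dot m|=2D\pi^2m/L^3$.
If $\phi$ is viable, the solution is global once $\psi(0)$ is large.
Integrating, we see that the supremum is at most $\psi(0)$.

If $\phi$ is not viable, then for any $\psi(0)>0$ the function $L$ reaches $0$ at a finite time $T_*$.
Because $\phi$ is nondecreasing, $L(t)^3\le3D\pi^2(T_*-t)$.
Hence $m(t):=\exp(-\int_0^t2D\pi^2L^{-3})$ tends to $0$ at $T_*$, and we extend it by $0$.
For this $m$ the integral equals $\psi(0)$, which is arbitrary.
\end{proof}

Near the critical constant, \eqref{eq:ODE} is close to a Riccati equation.
Put $s=\log t$ and
\[
\phi=At^{1/3}\big(1-\epsilon(s)\big),\qquad \psi=\tfrac23At^{1/3}\big(\rho(s)-\tfrac12\big).
\]
Then $\phi+\psi=\frac23At^{1/3}(1+\rho-\frac32\epsilon)$.
Since $(\frac23A)^3=6\pi^2D$, equation \eqref{eq:ODE} becomes
\begin{equation}\label{eq:Riccati}
\rho'=-\frac\epsilon2-F\big(\rho-\tfrac32\epsilon\big),\qquad F(u):=\frac{(1+u)^{-2}-1+2u}6,\quad u>-1.
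\end{equation}
Here $F(u)=u^2/2+O(u^3)$ near $0$, and $F$ is bounded below by a positive constant outside any neighborhood of $0$.

\begin{proof}[Proof of Corollary~\ref{cor:logs}]
Let $\epsilon_{k,\beta}(s)$ be the function $\epsilon$ that corresponds to \eqref{eq:hierarchy}.
By a classical criterion~\cite{Hille}, the equation
\begin{equation}\label{eq:linear}
f''+\tfrac14\epsilon_{k,\beta}f=0
\end{equation}
has an eventually positive solution if and only if $\beta\le1$.
(For $k=1$ this is Euler's equation, and the substitution $f(s)=s^{1/2}\tilde f(\log s)$ lowers $k$ by one.)

To treat $\beta\le1$, it suffices to take $\beta=1$.
Let $f$ be an eventually positive solution of \eqref{eq:linear} with parameters $(k+1,1)$, and let $\rho:=2f'/f$.
Since $f$ is concave and positive, $0\le\rho\le C/s$ for large $s$.
Therefore $F(\rho-\frac32\epsilon_{k,1})=\rho^2/2+O(s^{-3})$.
Also $\epsilon_{k+1,1}\ge\epsilon_{k,1}+s^{-5/2}$ for large $s$, so
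\[
\rho'=-\tfrac12\epsilon_{k+1,1}-\tfrac12\rho^2\le-\tfrac12\epsilon_{k,1}-F\big(\rho-\tfrac32\epsilon_{k,1}\big).
\]
This gives a subsolution, and $\phi$ is viable.

Now let $\beta>1$, and suppose that \eqref{eq:Riccati} has a solution on a half-line.
Then $\rho$ is eventually decreasing and is bounded below.
Its limit must be $0$, for otherwise $\rho'$ would stay below a negative constant.
In particular $\rho\ge0$.
For large $s$ we have $\rho'\le-\rho^2/8$ whenever $\rho\ge1/s$, so $\rho$ cannot cross the curve $C/s$ from below if $C$ is large.
Thus $\rho=O(1/s)$.
Fixing $\beta'\in(1,\beta)$, we obtain $\rho'\le-\frac12\epsilon_{k,\beta'}-\frac12\rho^2$ for large $s$.
Then $f:=\exp(\frac12\int\rho)$ is positive and satisfies $f''+\frac14\epsilon_{k,\beta'}f\le0$.
By Sturm's comparison theorem, this contradicts the criterion above.
\end{proof}

\section{Sub- and supersolutions}\label{sec:strips}

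Fix a lag $\phi$ and take $\eta$ from Lemma~\ref{lem:stable}.
From now on, $c$ and $C$ denote positive constants that may depend on $\phi$ and on the branching process, but not on the starting time $T$ introduced below.

We first smooth $\phi$.
Let $\chi$ be a smooth probability density supported in $(0,1)$, and for $t\ge1$ define
\[
\phi_\pm(t):=\int\phi\big((t^{1/3}\pm r)^3\big)\chi(r)\,dr.
\]
These functions are smooth and nondecreasing, and
\[
\phi\big((t^{1/3}-1)^3\big)\le\phi_-(t)\le\phi(t)\le\phi_+(t)\le\phi\big((t^{1/3}+1)^3\big).
\]
Let $\omega(r):=\phi((r+1)^3)-\phi((r-1)^3)$.
The derivatives of $\chi$ have integral zero, so $|\phi_\pm^{(j)}(t)|\le C\omega(t^{1/3})t^{-2j/3}$ for $1\le j\le3$.
Monotonicity gives $\omega(r)\le Cr$ and $\int_R^{2R}\omega\le CR$.
Hence for $t\ge2$ and $1\le j\le3$,
\begin{equation}\label{eq:smooth}
|\phi_\pm^{(j)}(t)|\le Ct^{(1-2j)/3},\qquad \int_1^tr^{1/3}|\ddot\phi_\pm(r)|\,dr\le C\log t.
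\end{equation}

Now fix a sign $\pm$ and a large integer $T$.
The upper sign will produce a supersolution and the lower sign a subsolution.
Let $\psi$ solve
\begin{equation}\label{eq:psi}
\dot\psi=-\frac{D\pi^2}{L^2},\qquad L:=\phi_\pm+\psi\pm3t^\eta,\qquad \psi(T)=T^{1/3}.
\end{equation}
Let $S_\pm(T)\in(T,\infty]$ be the first integer time at which $L\le\frac52t^\eta$.
The function $\psi$ decreases, and $L$ loses only $o(1)$ in unit time while $L\ge2t^\eta$.
Therefore
\begin{equation}\label{eq:L}
2t^\eta\le L\le Ct^{1/3}\quad\text{for }T\le t\le S_\pm(T).
\end{equation}
For large $T$, we have the following alternative:
\begin{equation}\label{eq:alternative}
\phi\text{ viable}\implies S_-(T)=\infty,\qquad \phi\text{ not viable}\implies S_+(T)<\infty.
\end{equation}
Indeed, if $\phi$ is viable, Lemma~\ref{lem:stable}(i) with $M=6$ provides a subsolution $\psi_0$ of the equation in \eqref{eq:psi} with $\phi_-+\psi_0-3t^\eta\ge3t^\eta$.
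It is bounded above, so $\psi_0(T)\le T^{1/3}$ for large $T$, and then $\psi\ge\psi_0$.
If instead $S_+(T)=\infty$, then $\phi_++3t^\eta$ is viable, and so is $\phi$ by Lemma~\ref{lem:stable}(ii).

We work in the moving strip
\[
\Sigma(t):=\big(-g(t),\ \psi(t)\pm t^\eta\big),\qquad g:=\phi_\pm\pm t^\eta.
\]
Its width is $\Lambda:=L\mp t^\eta$, which lies between $L/2$ and $3L/2$.
We write $z:=y+g(t)$ for the position relative to its left end.
To cover branching random walks at the same time, we fix $\kappa\in\R$ and $c_0>0$ and consider
\[
\cL:=\partial_t+D\partial_y^2+\kappa\partial_y^3.
\]
For BBM we will take $\kappa=0$.

\begin{lemma}\label{lem:test}
For large $T$, there exist functions $\Psi(t)$ and $q(t,y)$ such that
\[
w:=e^{q-\Psi}\sin(\pi z/\Lambda)
\]
has the following properties for $T\le t\le S_\pm(T)$ and $|z|\le2\Lambda$.
\begin{enumerate}
\item[(i)] $|q|\le C$, $\ \Psi(T)=T^{1/3}$, $\ |\Psi-\psi|\le C\log t$, and $|\dot\Psi|\le CL^{-2}$.
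\item[(ii)] $|\partial_t^j\partial_y^kw|\le Ce^{-\Psi}L^{-2j-k}$ whenever $2j+k\le4$.
\item[(iii)] If $c_0\le z\le\Lambda-c_0$, or if $\kappa=0$ and $0\le z\le\Lambda$, then
\[
\mp\cL w\ge ct^\eta L^{-3}w.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
With a large constant $M$ to be chosen, set
\[
\Psi:=\psi\pm M\int_T^t\Big(r^{1/3}|\ddot\phi_\pm|+\frac{\dot L}L\Big)dr,\qquad
q:=\frac1{2D}\Big(\frac{\dot\Lambda z^2}{2\Lambda}-\dot gz+\frac{\kappa\pi^2z}{\Lambda^2}\Big).
\]
Let $h:=\dot\phi_\pm+L^{-2}$.
From \eqref{eq:smooth}, \eqref{eq:psi}, and \eqref{eq:L}, we obtain
\begin{equation}\label{eq:h}
h\le\frac CL,\qquad |\dot g|+|\dot L|+|\dot\Lambda|\le Ch,\qquad |\ddot g|+|\ddot\Lambda|\le C\big(|\ddot\phi_\pm|+L^{-4}\big).
\end{equation}
Differentiating \eqref{eq:psi} once more, we see that the $j$-th derivatives of $g$, $L$, and $\Lambda$ are $O(L^{1-2j})$ for $1\le j\le3$.
Also $\dot\Psi=O(L^{-2})$, and $\dot\Psi$ is locally Lipschitz with derivative $O(L^{-4})$.
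Together with \eqref{eq:smooth}, these bounds give (i).
They also give (ii), since each derivative in $y$ gains a factor $L^{-1}$ and each derivative in $t$ gains $L^{-2}$.
(For $j=2$ the bound holds almost everywhere, which is all we need.)

For (iii), write $\alpha:=\pi z/\Lambda$, so that $\alpha_y=\pi/\Lambda$ and $\alpha_t=\alpha_y(\dot g-z\dot\Lambda/\Lambda)$.
We chose $q$ so that $\alpha_t+2Dq_y\alpha_y-\kappa\alpha_y^3=0$.
Consequently
\[
\cL w=e^{q-\Psi}(a\sin\alpha+b\cos\alpha),
\]
where
\begin{align*}
a&=-\dot\Psi-D\alpha_y^2+q_t+D(q_{yy}+q_y^2)+\kappa\big(q_y^3+3q_yq_{yy}-3q_y\alpha_y^2\big),\\
b&=3\kappa\alpha_y(q_y^2+q_{yy}).
\end{align*}
Define the error rate $\cE:=t^{1/3}|\ddot\phi_\pm|+h/L$.
By \eqref{eq:h}, we have $|q_y|\le Ch$, $|q_{yy}|\le Ch/L$, and $|q_t|\le C\cE$.
Moreover $\dot L/L=h/L+O(L^{-3})$.
Hence
\[
\mp a\ge\mp D\pi^2\big(L^{-2}-\Lambda^{-2}\big)+(M-C)\cE-CML^{-3},\qquad |b|\le C|\kappa|\,\cE/L,
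\]
with $C$ independent of $M$.
Because $\Lambda=L\mp t^\eta$, the first term in the bound for $\mp a$ is at least $\frac12D\pi^2t^\eta L^{-3}$.
If $c_0\le z\le\Lambda-c_0$, then $\sin\alpha\ge c_0/L$, so $|b|\le C\cE\sin\alpha$.
If $\kappa=0$, then $b=0$.
In either case, (iii) follows by taking first $M$ and then $T$ large.
\end{proof}

We record two consequences of (i) for large $T$.
With the lower sign,
\begin{equation}\label{eq:small}
y-\Psi\le-t^\eta/2\quad\text{for }y\in\Sigma(t).
\end{equation}
With the upper sign,
\begin{equation}\label{eq:large}
e^{y-\Psi}\ge2\ \text{ for }y\ge\psi+\tfrac12t^\eta,\qquad e^yw\ge2\ \text{ for }\psi+\tfrac12t^\eta\le y\le\psi+\tfrac34t^\eta.
\end{equation}
In the last bound we used $\sin\alpha\ge c/L$.

\section{Survival: the proof of Proposition~\ref{prop:survival}}\label{sec:survival}

Take the lower sign, with $D=1$ and $\kappa=0$.
Define $\lu:=e^yw$ on $\Sigma(t)$ and $\lu:=0$ elsewhere.
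By \eqref{eq:small} and Lemma~\ref{lem:test}(ii), for large $T$ we have $0\le\lu\le1/t$, and $\lu$ is $1$-Lipschitz in $y$.

\begin{lemma}\label{lem:McKean}
Let $T\le t_0<t_1\le S_-(T)$ be finite.
Consider a one-dimensional BBM in the frame $Y=X-2t$, started from $y$ at time $t_0$.
Let $\cA$ be the set of particles at time $t_1$ whose ancestors stayed in $\Sigma(t)$ throughout $[t_0,t_1]$.
Then
\[
\E\prod_{p\in\cA}\Big[1-(t_0/t_1)^5\,\lu\big(t_1,Y_{t_1}(p)\big)\Big]\le1-\lu(t_0,y).
\]
In particular, $\cA$ is nonempty with probability at least $\lu(t_0,y)$.
\end{lemma}

\begin{proof}
Both sides equal $1$ if $y\notin\Sigma(t_0)$.
Let $\lambda(t):=(t_0/t)^5$.
By McKean's formula~\cite{McKean}, the left side is $1-U(t_0,y)$, where $U$ solves \eqref{eq:KPP} in the strip, vanishes on its sides, and equals $\lambda\lu$ at time $t_1$.
Lemma~\ref{lem:test}(iii) and \eqref{eq:L} give
\[
\cL(\lambda w)-e^y(\lambda w)^2\ge\lambda w\big(ct^{\eta-1}-5/t-\lu\big)\ge0.
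\]
In view of \eqref{eq:tilted}, $\lambda\lu$ is a subsolution of the same backward problem.
The comparison principle yields $U\ge\lambda\lu$.
\end{proof}

This already proves survival in one fixed direction.
To reach all directions, we show that the sum of $\lu$ over the surviving particles grows with overwhelming probability, and then take a union bound over fine nets.

\begin{proof}[Proof of Proposition~\ref{prop:survival}]
Fix a large $T$, so that $S_-(T)=\infty$ by \eqref{eq:alternative}.
Let $t_k:=2^kT$, and let $\Theta_k$ be an $e^{-5t_k}$-net of $S^{d-1}$ with at most $Ce^{5dt_k}$ points.
A \emph{chain} is a sequence $(\theta_0,\dots,\theta_k)$ with $\theta_j\in\Theta_j$ and $|\theta_{j+1}-\theta_j|\le2e^{-5t_j}$.
For each $k$ there are at most $e^{Ct_k}$ chains.

Given a chain and $i\le k+1$, let $\cA_i\subset\cP_{t_i}$ consist of the particles whose ancestors satisfy
\[
\theta_j\cdot X_t-2t\in\Sigma(t)\quad\text{for all }t\in[t_j,t_{j+1}]\text{ and }0\le j<i.
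\]
Define
\[
W_k:=\sum_{p\in\cA_k}\lu\big(t_k,\theta_k\cdot X_{t_k}(p)-2t_k\big),\qquad
W_k':=\sum_{p\in\cA_{k+1}}\lu\big(t_{k+1},\theta_k\cdot X_{t_{k+1}}(p)-2t_{k+1}\big).
\]

Let $E$ be the event that at time $T$ there are at most $e^T$ particles, all lie in $B(0,3T)$, and every unit ball centered in $B(0,\frac52T)$ contains at least $e^{T/2}$ of them.
This event has positive probability, and we condition on it.
Since $\lu(T,y)\ge e^{-T^{1/3}}$ for $|y-\frac12T^{1/3}|\le1$, we have $W_0\ge T^2$ for every $\theta_0$.

Apply Lemma~\ref{lem:McKean} to the descendants of each particle in $\cA_k$, projected on $\theta_k$.
Using $e^{-2x}\le1-x\le e^{-x}$ for $0\le x\le\frac12$, we find
\[
\E\big[e^{-W_k'/16}\,\big|\,\mathcal F_{t_k}\big]\le e^{-W_k},
\]
where $(\mathcal F_t)$ is the natural filtration.
By Markov's inequality,
\begin{equation}\label{eq:growth}
\P\big[W_k\ge t_k^2\text{ and }W_k'<8t_k^2\,\big|\,E\big]\le e^{-t_k^2/2}.
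\end{equation}
Given $E$, the expected population at time $t\ge T$ is at most $e^t$.
The expected number of particles outside $B(0,10t)$ is at most $Ce^{t-49t/8}$.
So for large $T$, the following hold with conditional probability at least $\frac12$:
\begin{enumerate}
\item[(a)] the event in \eqref{eq:growth} occurs for no $k$ and no chain;
\item[(b)] for all $k$, there are at most $e^{2t_k}$ particles at time $t_k$, and all lie in $B(0,10t_k)$.
\end{enumerate}
Because $\lu$ is $1$-Lipschitz, (b) implies
\[
|W_{k+1}-W_k'|\le e^{2t_{k+1}}\cdot10t_{k+1}\cdot2e^{-5t_k}\le1.
\]
By (a) and induction, $W_k\ge t_k^2$ for all $k$ and all chains.

Given $\theta\in S^{d-1}$, choose $\theta_k\in\Theta_k$ within $e^{-5t_k}$ of $\theta$.
These points form chains.
The corresponding sets $\cA_k$ are finite and nonempty, and each member of $\cA_{k+1}$ descends from a member of $\cA_k$.
By K\"onig's lemma, some ray passes through all of them.
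For $t\in[t_k,t_{k+1}]$, this ray satisfies
\[
\theta\cdot X_t\ge2t-\phi_-(t)+t^\eta-e^{-5t_k}|X_t|.
\]
Almost surely $\max_p|X_t(p)|=O(t)$, so the last term tends to zero.
Since $\phi_-\le\phi$, the proposition follows.
\end{proof}

\section{Necessity of the condition}\label{sec:extinction}

In this section $d=D=1$ and $\kappa=0$.

\begin{proof}[Proof of Proposition~\ref{prop:extinction}]
Take the upper sign and $S:=S_+(T)$, which is finite by \eqref{eq:alternative}.
Let $v(t,y)$ be the probability that a BBM started from $(t,y)$, in the moving frame, has a lineage that stays above $-\phi_+$ during $[t,S]$.
Then $0\le v\le1$, and $v$ solves \eqref{eq:KPP} for $y>-\phi_+(t)$ and vanishes on this smooth boundary.
We compare $v$ with $e^yw$ in the region
\[
\Omega:=\big\{(t,y):T\le t<S,\ -\phi_+(t)<y<\psi(t)+\tfrac12t^\eta\big\}.
\]
This region lies inside the strip, so Lemma~\ref{lem:test}(iii) gives $\cL w\le0$ there.
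By \eqref{eq:tilted}, $e^yw$ is a supersolution of the backward equation.
On the left side of $\Omega$ we have $v=0\le e^yw$.
On the right side we have $v\le1<e^yw$ by \eqref{eq:large}.
The width of $\Omega$ is $L-\frac52t^\eta$, which is nonpositive at time $S$, so there is no terminal condition to check.
Thus $v\le e^yw$ in $\Omega$.

To the right of $\Omega$ we use $v\le1$ and \eqref{eq:large}.
Since $\Psi(T)=T^{1/3}$, we conclude that
\[
v(T,y)\le Ce^{y-T^{1/3}}\quad\text{for all }y\in\R.
\]
Now $\phi\le\phi_+$, and $\E\sum_{p\in\cP_T}e^{X_T(p)-2T}=1$.
The probability in the proposition is therefore at most
\[
\E\sum_{p\in\cP_T}v\big(T,X_T(p)-2T\big)\le Ce^{-T^{1/3}}.\qedhere
\]
\end{proof}

The two constructions also determine how quickly the population dies.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We first claim that for both signs,
\begin{equation}\label{eq:lifetime}
\frac{\log S_\pm(T)}{\log T}\to\exp\Big(\frac{2\pi}{\sqrt{\beta-1}}\Big)=\frac1{3\gamma}\quad\text{as }T\to\infty.
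\end{equation}
Here $\phi_\pm-\phi$ is bounded.
So \eqref{eq:psi} takes the form \eqref{eq:Riccati} with $\epsilon=(\beta+o(1))s^{-2}$, and $\rho$ starts from a positive constant at $s_0=\log T$.
Fix a small $\nu>0$.
The function $\rho$ decreases, and it does so at a rate bounded away from zero when $|\rho|\ge\nu$.
Hence it reaches $\nu$ within $s$-time $O_\nu(1)$.
Likewise, once it reaches $-\nu$, the time $s=\log S_\pm(T)$ follows within $O_\nu(1)$.

While $|\rho|\le\nu$, and for large $T$,
\[
\rho'=-\big(1+O(\nu)\big)\Big(\frac{\rho^2}2+\frac\beta{2s^2}\Big).
\]
Set $\zeta:=s\rho/2$.
Since $\beta>1$, the quadratic $\zeta^2-\zeta+\beta/4$ is comparable to $\zeta^2+1$, and
\[
\frac{d\zeta}{d\log s}=-\big(1+O(\nu)\big)\big(\zeta^2-\zeta+\beta/4\big).
\]
In this phase $\zeta$ runs from above $\nu s_0/2$ to below $-\nu s_0/2$.
So $\log s$ increases by
\[
\big(1+O(\nu)+o(1)\big)\int_\R\frac{d\zeta}{\zeta^2-\zeta+\beta/4}=\big(1+O(\nu)+o(1)\big)\frac{2\pi}{\sqrt{\beta-1}}.
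\]
Letting $T\to\infty$ and then $\nu\to0$ proves \eqref{eq:lifetime}.

Let $P(S)$ be the probability of being alive at time $S$.
The proof of Proposition~\ref{prop:extinction} gives $P(S_+(T))\le Ce^{-T^{1/3}}$.
In the other direction, \eqref{eq:Kesten} shows that with probability at least $e^{-CT^{1/3}}$, some lineage stays above $2t-\phi(0)$ up to time $T$.
The chance of further survival is nondecreasing in the position at time $T$.
By Lemma~\ref{lem:McKean}, this lineage therefore has descendants alive at time $S_-(T)$ with probability at least $\lu(T,-\phi(0))\ge ce^{-T^{1/3}}$.
Thus $P(S_-(T))\ge e^{-CT^{1/3}}$.

Given $\nu\in(0,3\gamma)$ and a large $S$, \eqref{eq:lifetime} yields
\[
S_+\big(\lfloor S^{3\gamma-\nu}\rfloor\big)\le S\le S_-\big(\lfloor S^{3\gamma+\nu}\rfloor\big).
\]
Since $P$ is nonincreasing and $\nu$ is arbitrary, the theorem follows.
\end{proof}

\section{Branching random walks}\label{sec:BRW}

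We now prove Theorem~\ref{thm:BRW} with the same test functions.
By \eqref{eq:boundary}, there is a random variable $\xi$ with
\[
\E f(\xi)=\E\sum_ie^{Y_i}f(Y_i)\quad\text{for all measurable }f\ge0.
\]
It has mean $0$ and variance $2D$, and \eqref{eq:moments} gives $\E e^{\delta\xi}+\E e^{-\xi}<\infty$.
In Lemma~\ref{lem:test} we take $\kappa:=\E\xi^3/6$, and we choose $c_0>0$ so that both $\xi\ge3c_0$ and $\xi\le-3c_0$ have positive probability.

Fix an integer horizon $S$.
Let $v_n(y)$ be the probability that the killed walk, started from $y$ in generation $n$, is alive in generation $S$.
It is nondecreasing in $y$, and for $n<S$ it satisfies the discrete Fisher--KPP equation
\begin{equation}\label{eq:recursion}
v_n(y)=\mathbf 1_{\{y\ge-\phi(n)\}}\Big(1-\E\prod_i\big[1-v_{n+1}(y+Y_i)\big]\Big).
\end{equation}

Let $b_n:=n^{\eta/2}$.
Below, $L$ and $\Psi$ are evaluated at time $n$ unless indicated.
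Over one unit of time, $\Psi$ and the ends of the strip move by $o(1)$.
For $y\in\Sigma(n)$ and $|\xi|\le b_n$, Lemma~\ref{lem:test}(ii) gives
\[
w(n+1,y+\xi)=w+\xi w_y+w_t+\tfrac12\xi^2w_{yy}+\xi w_{ty}+\tfrac16\xi^3w_{yyy}+O\big((1+\xi^4)e^{-\Psi}L^{-4}\big),
\]
where the right side is evaluated at $(n,y)$.
Truncation at $b_n$ changes the first four moments of $\xi$, and its total mass, by $O(e^{-cb_n})$.
Hence
\begin{equation}\label{eq:Taylor}
\E\big[w(n+1,y+\xi);\,|\xi|\le b_n\big]=w(n,y)+\cL w(n,y)+O\big(e^{-\Psi}L^{-4}\big).
\end{equation}
If $y$ is at distance at least $c_0$ from the ends of $\Sigma(n)$, then $w(n,y)\ge ce^{-\Psi}/L$.
For such $y$ and large $T$, Lemma~\ref{lem:test}(iii) and \eqref{eq:Taylor} yield
\begin{equation}\label{eq:gain}
\mp\Big(\E\big[w(n+1,y+\xi);\,|\xi|\le b_n\big]-w(n,y)\Big)\ge cn^\eta e^{-\Psi}L^{-4}.
\end{equation}

\subsection{Extinction}
Suppose $\phi$ is not viable.
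Take the upper sign and $S:=S_+(T)<\infty$.
We show by backward induction on $n\in[T,S]$ that
\begin{equation}\label{eq:induction}
v_n(y)\le e^yw(n,y)\quad\text{for }y\in I_n:=\big[-\phi_+(n),\ \psi(n)+\tfrac12n^\eta\big).
\end{equation}
This holds for $n=S$ because $I_S$ is empty.
Assume that it holds for $n+1$.
The function $v_{n+1}$ vanishes below $-\phi_+(n+1)$ and is at most $1$ everywhere.
With \eqref{eq:large}, this has two consequences.
First,
\begin{equation}\label{eq:global}
v_{n+1}(y')\le Ce^{y'-\Psi(n+1)}\quad\text{for all }y'\in\R.
\end{equation}
Second, $v_{n+1}(y')\le e^{y'}w(n+1,y')$ for all $y'$ within $b_n$ of $I_n$, since such points lie in $\Sigma(n+1)$ at distance at least $\frac14(n+1)^\eta$ from its ends.
For $y\in I_n$, \eqref{eq:recursion} now gives
\[
v_n(y)\le\E\sum_iv_{n+1}(y+Y_i)\le e^y\Big(\E\big[w(n+1,y+\xi);\,|\xi|\le b_n\big]+Ce^{-\Psi}\,\P[|\xi|>b_n]\Big).
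\]
By \eqref{eq:gain}, the right side is at most $e^yw(n,y)$.
This proves \eqref{eq:induction}.

The bound \eqref{eq:global} then holds at time $T$ as well, so $v_T(y)\le Ce^{y-T^{1/3}}$.
By \eqref{eq:boundary}, the sum of $e^y$ over the positions in generation $T$ of the walk without killing has mean $1$.
So the killed walk reaches generation $S_+(T)$ with probability at most $Ce^{-T^{1/3}}$.
As $T$ is arbitrarily large, it dies out almost surely.

\subsection{Survival}
Suppose $\phi$ is viable.
Take the lower sign and fix a large $T$, so that $S_-(T)=\infty$.
Let $\underline w:=w$ on the strip and $\underline w:=0$ elsewhere.
For any horizon $S>T$, we show by backward induction on $n\in[T,S]$ that
\begin{equation}\label{eq:induction-lower}
v_n(y)\ge e^y\underline w(n,y)\quad\text{for all }y\in\R.
\end{equation}
This holds for $n=S$, because the strip lies above $-\phi$ and $e^y\underline w\le1$ by \eqref{eq:small}.
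Assume that it holds for $n+1$, and let $y\in\Sigma(n)$.
Define
\[
Q:=\sum_ie^{y+Y_i}\,\underline w(n+1,y+Y_i)\,\mathbf 1_{\{|Y_i|\le b_n\}}.
\]
Then \eqref{eq:recursion} gives $v_n(y)\ge\E(1-e^{-Q})\ge\E Q-\E Q^{1+\delta}$.
We have $Q\le CNe^{y-\Psi+b_n}$.
So \eqref{eq:moments} and \eqref{eq:small} imply
\[
\E Q^{1+\delta}\le Ce^{y-\Psi}e^{2b_n-\delta n^\eta/2}\le e^{y-\Psi}L^{-4}.
\]
It remains to check that
\begin{equation}\label{eq:needed}
e^{-y}\E Q=\E\big[\underline w(n+1,y+\xi);\,|\xi|\le b_n\big]\ge w(n,y)+e^{-\Psi}L^{-4}.
\end{equation}
The function $w$ is nonpositive within distance $\Lambda$ outside the strip, so $\underline w\ge w$ at all points in this expectation.
If $y$ is at distance at least $c_0$ from the ends of $\Sigma(n)$, then \eqref{eq:needed} follows from \eqref{eq:gain}.

Otherwise, with probability at least $c$, we have $|\xi|\le b_n$ and $y+\xi$ lies outside $\Sigma(n+1)$ by at least $c_0$.
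On this event, $\underline w-w\ge ce^{-\Psi}/L$.
On the other hand, $|\cL w|\le Ce^{-\Psi}L^{-2}$ by Lemma~\ref{lem:test}(ii).
Using \eqref{eq:Taylor}, we see that the left side of \eqref{eq:needed} is at least $w(n,y)+ce^{-\Psi}/L$.
This proves \eqref{eq:needed}, and hence \eqref{eq:induction-lower}.

Letting $S\to\infty$, we conclude that a particle at $\frac12T^{1/3}$ in generation $T$ founds a surviving family with positive probability.
The same is true at any higher position.
Finally, with positive probability some lineage makes $T$ consecutive steps of size at least $3c_0$.
It stays above $-\phi$ and ends above $\frac12T^{1/3}$.
Thus the killed walk survives with positive probability, which completes the proof of Theorem~\ref{thm:BRW}.
\qed

\begin{thebibliography}{99}

\bibitem{BG}
J.~B\'erard and J.-B.~Gou\'er\'e,
\emph{Survival probability of the branching random walk killed below a linear boundary},
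Electron. J. Probab. \textbf{16} (2011), 396--418.

\bibitem{BCF}
J.~Berestycki, L.~Chataignier, and G.~Flath,
\emph{Almost sure path localisation for the derivative martingale of branching Brownian motion},
arXiv:2608.06263 (2026).

\bibitem{Bramson}
M.~Bramson,
\emph{Maximal displacement of branching Brownian motion},
Comm. Pure Appl. Math. \textbf{31} (1978), 531--581.

\bibitem{DS}
B.~Derrida and D.~Simon,
\emph{The survival probability of a branching random walk in presence of an absorbing wall},
Europhys. Lett. \textbf{78} (2007), 60006.

\bibitem{FZ}
M.~Fang and O.~Zeitouni,
\emph{Consistent minimal displacement of branching random walks},
Electron. Commun. Probab. \textbf{15} (2010), 106--118.

\bibitem{FHS}
G.~Faraud, Y.~Hu, and Z.~Shi,
\emph{Almost sure convergence for stochastically biased random walks on trees},
Probab. Theory Related Fields \textbf{154} (2012), 621--660.

\bibitem{GMR}
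C.~Graham, L.~Mytnik, and L.~Ryzhik,
\emph{Persistent anisotropy in multi-dimensional branching Brownian motion},
arXiv:2608.20537 (2026).

\bibitem{HR}
S.~C.~Harris and M.~I.~Roberts,
\emph{The unscaled paths of branching Brownian motion},
Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{48} (2012), 579--608.

\bibitem{Hille}
E.~Hille,
\emph{Non-oscillation theorems},
Trans. Amer. Math. Soc. \textbf{64} (1948), 234--252.

\bibitem{Hu}
Y.~Hu,
\emph{The almost sure limits of the minimal position and the additive martingale in a branching random walk},
J. Theoret. Probab. \textbf{28} (2015), 467--487.

\bibitem{Jaffuel}
B.~Jaffuel,
\emph{The critical barrier for the survival of branching random walk with absorption},
Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{48} (2012), 989--1009.

\bibitem{Kesten}
H.~Kesten,
\emph{Branching Brownian motion with absorption},
Stochastic Process. Appl. \textbf{7} (1978), 9--47.

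\bibitem{McKean}
H.~P.~McKean,
\emph{Application of Brownian motion to the equation of Kolmogorov--Petrovskii--Piskunov},
Comm. Pure Appl. Math. \textbf{28} (1975), 323--331.

\bibitem{Novikov}
A.~A.~Novikov,
\emph{On estimates and the asymptotic behavior of nonexit probabilities of a Wiener process to a moving boundary},
Math. USSR-Sb. \textbf{38} (1981), 495--505.

\bibitem{RSY}
Y.-X.~Ren, R.~Song, and F.~Yang,
\emph{From killed BBM with drift to BBM: the extremal process},
arXiv:2609.28989 (2026).

\bibitem{Roberts}
M.~I.~Roberts,
\emph{Fine asymptotics for the consistent maximal displacement of branching Brownian motion},
Electron. J. Probab. \textbf{20} (2015), no.~28.

\end{thebibliography}

\end{document}
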